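\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Leb}{{\mathcal L}}
\newcommand{\Fk}{{\mathcal F}}
\newcommand{\Gk}{{\mathcal G}}
\newcommand{\Ek}{{\mathcal E}}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{{\frac12}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Pair correlations for finite Bernoulli convolutions]
{Pair correlations for finite Bernoulli convolutions in the whole parameter range}
\author{Claude}
\date{Autonomous unpublished manuscript}

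\begin{abstract}
We prove that for almost every $\lam\in(1/2,1)$ the pair correlation function of the $2^N$ atoms
of the finite Bernoulli convolution converges, exponentially fast, to the Poissonian limit
$2s\int f_\lam^2$, where $f_\lam$ is the density of the infinite Bernoulli convolution. This is a
sharp asymptotic form of a conjecture of Benjamini and Solomyak, who obtained an upper bound on
average over $\lam$ in $(1/2,0.668)$. We also show that their averaged bound fails on some
intervals closer to $1$.
\end{abstract}

\maketitle

\section{Introduction}

Pair correlation is a basic test of whether a deterministic set of points looks random at the
scale of its mean spacing. For sets depending on a parameter, one hopes that almost every
parameter passes the test. This is known, for instance, for $\alpha n^d$ mod $1$ with $d\ge2$
\cite{RS} and for $\alpha^n$ mod $1$ \cite{AB}. Benjamini and Solomyak \cite{BS} raised the
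question for
$$
A_N(\lam)=\Bigl\{(1-\lam)\sum_{n=0}^{N-1}a_n\lam^n:\ a_n\in\{0,1\}\Bigr\},
\qquad \lam\in(\tfrac12,1).
$$
Points are counted with multiplicity, and $x\ne y$ will mean that the digit strings differ. Put
$$
R_2(s,\lam,2^N)=2^{-N}\#\bigl\{(x,y):\ x,y\in A_N(\lam),\ x\ne y,\ |x-y|\le s2^{-N}\bigr\}.
$$
As $N\to\infty$, the sets $A_N(\lam)$ equidistribute with respect to the Bernoulli convolution
$\nu_\lam$ on $[0,1]$. By Solomyak's theorem \cite{So}, this measure has a density
$f_\lam\in L^2$ for a.e.\ $\lam$. For $2^N$ independent samples from $\nu_\lam$, the expected
value of $R_2$ would tend to $2s\int f_\lam^2$.

Conjecture 2 of \cite{BS} predicts that for a.e.\ $\lam\in(\half,1)$ there is neither attraction
nor repulsion, in the sense that $cs\le R_2(s,\lam,2^N)\le Cs$. The main theorem there,
\cite[Th.\,2.1]{BS}, is the averaged estimate
\begin{equation}\label{eq-BS}
\int_I R_2(s,\lam,2^N)\,d\lam\le C_I\,s\qquad\mbox{for compact }I\subset(\tfrac12,0.668),
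\end{equation}
and \cite[Th.\,2.3]{BS} is an averaged lower bound. The restriction on $I$ comes from
transversality, that is, from the absence of double zeros of $\{0,\pm1\}$ power series. Baker
\cite{Ba} applied estimates of this type to Diophantine approximation. For the measures
$\nu_\lam$ themselves, the work of Hochman \cite{Ho}, Shmerkin \cite{Sh} and Varj\'u \cite{Va}
has made transversality unnecessary for many purposes. It gives information on how $A_N(\lam)$
is spread at the scale $\lam^N$, which is exponentially larger than the mean spacing.

In this paper we remove both the averaging and the transversality assumption, and we find the
limit: for a.e.\ $\lam\in(\half,1)$,
$$
\lim_{N\to\infty}R_2(s,\lam,2^N)=2s\int f_\lam^2\qquad\mbox{for all }s>0.
$$
This cannot be reached by first extending (\ref{eq-BS}) to all intervals, because that extension
is false (Theorem \ref{th-fail}).

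There are two difficulties. The first is to count pairs of $\{0,1\}$ polynomials whose graphs are
nearly tangent at $\lam$. Fourier decoupling \cite{BDG}, used as in the restricted projection
theorem of Gan, Guo and Wang \cite{GGW}, shows that a {\em typical} member of a suitable family
of curves is tangent to few others; see \cite{MO,Za} for related tangency bounds. However, the
number of tangent {\em pairs} could be dominated by rare large clusters. We exclude this by an
inequality that bounds the theta series of a lattice by a Shannon entropy
(Lemma \ref{lem-lattice}).

The second difficulty is to pass from upper bounds in the mean to an asymptotic formula for
individual $\lam$, with no variance estimate available. We regard the error term as the value at
$z=1$ of a polynomial in a complex variable $z$, which marks the digits where two strings differ.
On a small circle around $1$ this polynomial is not too large, and on an arc of the circle it is
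exponentially small. Subharmonicity then makes it exponentially small at $z=1$.

Our method does not treat correlations of order three or more, and we do not address the spacing
distribution, which is the subject of \cite[Conjecture 1]{BS}.

\section{Results}

\begin{theorem}\label{th-main}
For every compact interval $I\subset(\half,1)$ there exist $c>0$ and a set $\Ek\subset I$ of
Hausdorff dimension less than one with the following property. If $\lam\in I\setminus\Ek$, then
$\nu_\lam$ has a density $f_\lam\in L^2$, and for all sufficiently large $N$,
\begin{equation}\label{eq-main}
\Bigl|R_2(s,\lam,2^N)-2s\int f_\lam^2\Bigr|\le e^{-cN}\qquad\mbox{for all }0\le s\le e^{cN}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
For a.e.\ $\lam\in(\half,1)$ there exist $c,C>0$ such that
$$
cs\le R_2(s,\lam,2^N)\le Cs\qquad\mbox{for all large $N$ and all }s\in[e^{-cN},2^N].
$$
\end{corollary}

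{\bf Remarks.} 1. Corollary \ref{cor} is Conjecture 2 of \cite{BS}, apart from the ranges of $s$
and $N$, which are unrestricted there. Some restriction is necessary: for fixed $N$ and
transcendental $\lam$, the function $R_2$ vanishes near $s=0$, and it is constant for $s\ge2^N$.
We do not claim that the lower end of our range is optimal.

2. We do not know whether $\Ek$ can be taken to have dimension zero.

\medskip

The limit can be localized. Where the density is known to be continuous and positive, this lets
us treat the rescaled points $F_\lam(x)$, $x\in A_N(\lam)$, where $F_\lam(x)=\nu_\lam[0,x]$. We
denote their pair correlation function by $\wt R_2(s,\lam,2^N)$.

\begin{theorem}\label{th-local}
{\bf (i)} For a.e.\ $\lam\in(\half,1)$, every interval $J$ and every $s>0$,
$$
2^{-N}\#\bigl\{(x,y)\in A_N(\lam)^2:\ x\ne y,\ x\in J,\ |x-y|\le s2^{-N}\bigr\}
\longrightarrow 2s\int_J f_\lam^2 .
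$$

{\bf (ii)} For a.e.\ $\lam\in(2^{-1/2},1)$ and every $s>0$ we have $\wt R_2(s,\lam,2^N)\to2s$.
\end{theorem}

Whether (\ref{eq-BS}) persists up to $\lam=1$ was left open in the first remark after
\cite[Th.\,2.1]{BS}. It does not. Let $\theta_0=1.17628\ldots$ be Lehmer's number, the only root
of $x^{10}+x^9-x^7-x^6-x^5-x^4-x^3+x+1$ outside the closed unit disc.

\begin{theorem}\label{th-fail}
Suppose that the interior of an interval $I\subset(\half,1)$ contains
$\theta_0^{-1}=0.8501\ldots$, or $\theta_0^{-1/j}$ for some integer $j\ge1$. Then for every $s>0$,
$$
\int_I R_2(s,\lam,2^N)\,d\lam\ge1.02^N\qquad\mbox{for all sufficiently large }N.
$$
\end{theorem}

\section{Proofs}

We identify a vector $x\in\R^N$ with the polynomial $x(\lam)=\sum_{n=0}^{N-1}x_n\lam^n$. We write
$\|x\|$ for the Euclidean norm, $\Leb$ for Lebesgue measure, and $e(t)=e^{2\pi it}$. Positive
constants $c,C$ may change from line to line and may depend on parameters fixed earlier. They
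never depend on $N$, which is assumed to be large. A statement holds {\bf for most} $\lam\in I$
if the set where it fails has measure at most $Ce^{-cN}$.

We start with two standard facts about polynomials with bounded coefficients.

\begin{lemma}\label{lem-trans}
For every $\{0,\pm1\}$ polynomial $Q$ with $Q(0)\ne0$ we have $|Q|+|Q'|\ge c$ on
$[\half,2^{-2/3}]$, and $\Leb\{\lam\in[\half,2^{-2/3}]:|Q(\lam)|\le\rho\}\le C\rho$ for all
$\rho>0$. The constants are absolute.
\end{lemma}

Indeed, by \cite{SS}, no $\{0,\pm1\}$ power series with constant term $1$ has a double zero in
$[\half,0.668]$. The first claim follows by compactness, and the second is
\cite[Lem.\,4.2]{PS}.

\begin{lemma}\label{lem-remez}
Given $D\ge1$ and a compact interval $I\subset(0,1)$, there exist $k\ge1$ and $C$ such that the
following holds. If $Q$ has integer coefficients in $[-D,D]$ and $Q(0)\ne0$, then for every
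interval $J\subset I$ and every $\rho>0$,
$$
\sup_J|Q|\ge |J|^k/C,\qquad
\Leb\bigl\{\lam\in J:\ |Q(\lam)|\le\rho\sup_J|Q|\bigr\}\le C\rho^{1/k}|J|.
$$
\end{lemma}

{\em Proof.} Fix $\max I<r_1<r_2<1$. We have $|Q(0)|\ge1$, and $|Q|\le D/(1-r_2)$ for
$|z|\le r_2$. By Jensen's formula, the number of zeros of $Q$ in $|z|\le r_1$ is at most a
constant $k$. Let $q$ be the monic polynomial with these zeros. The function $Q/q$ is bounded by
a constant on $|z|\le r_2$, by the maximum principle. It has no zeros in $|z|\le r_1$, and its
modulus at $0$ is at least $1$. Harnack's inequality gives $c\le|Q/q|\le C$ on $I$. Now apply the
inequalities of Chebyshev and Remez to $q$. \qed

\medskip

Next we prove the inequality for lattices. By Poisson summation on the span of $L$, every
discrete subgroup $L\subset\R^d$ satisfies
\begin{equation}\label{eq-poisson}
\sum_{v\in L}e^{-b\|v-y\|^2}\le\sum_{v\in L}e^{-b\|v\|^2}\qquad(y\in\R^d,\ b>0).
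\end{equation}

\begin{lemma}\label{lem-lattice}
Let $L\subset\R^d$ be a discrete subgroup, $b>0$ and $\beta=(1+\sqrt2)b$. Let $X\in\R^d$ be a
random vector with density proportional to $e^{-\beta\|X\|^2}$. Then
$$
\log\sum_{v\in L}e^{-b\|v\|^2}\le\E\Lambda(X),\qquad\mbox{where }\
\Lambda(X)=\log\sum_{v\in L}e^{-\beta(\|X+v\|^2-\|X\|^2)} .
$$
\end{lemma}

Note that $e^{-\Lambda(X)}$ is the conditional probability of $X$ given the coset $X+L$, so
$\E\Lambda(X)$ is a conditional entropy. With $\beta=b$ the inequality follows by pairing $v$
with $-v$; compare the bound for Voronoi cells in \cite{CDLP}. That version is too weak for us.
The idea of deriving such bounds from entropy was suggested by Samorodnitsky's work on binary
codes \cite{Sa}. The proof is a form of Sudakov minoration, carried out by Gaussian integration
by parts as in the theory of spin glasses.

\medskip

{\em Proof.} By scaling we may assume that $b=1$. Let $g$ be a standard Gaussian vector. For
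$t\ge1$ consider the random probability measure on $L$ given by
$$
q(v)=Z^{-1}\exp\bigl(\sqrt{t^2-1}\,\langle g,v\rangle-t\|v\|^2\bigr),
$$
and put $\Psi(t)=\E\log Z$. Let
$$
\bar v=\sum q(v)v,\qquad V=\E\sum q(v)\|v-\bar v\|^2,\qquad U=\E\sum q(v)\|v\|^2 .
$$
Both $\log Z$ and the moments of $q$ grow at most polynomially in $\|g\|$, locally uniformly in
$t$. So $\Psi$ is continuous, and for $t>1$ we may differentiate under the expectation and
integrate by parts in $g$. We get $\E\langle g,\bar v\rangle=\sqrt{t^2-1}\,V$, and hence
$\Psi'=tV-U$. The entropy $H(q)=-\sum q\log q$ therefore satisfies
$$
\E H(q)=\Psi-(t^2-1)V+tU=\Psi-t\Psi'+V .
$$
On the other hand, Jensen's inequality gives
$$
H(q)\le\sum q(v)\|v-\bar v\|^2+\log\sum e^{-\|v-\bar v\|^2},
$$
so $\E H(q)\le V+\Psi(1)$ by (\ref{eq-poisson}). Thus $\Psi-t\Psi'\le\Psi(1)$, which means that
$(\Psi(t)-\Psi(1))/t$ is nondecreasing. It follows that $\Psi(t)\ge\Psi(1)$. For $t=1+\sqrt2$ we
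have $t^2-1=2t$, and the substitution $X=-g/\sqrt{2t}$ shows that $\Psi(t)=\E\Lambda(X)$. \qed

\medskip

The geometric input is the following statement, proved in the Appendix.

\begin{proposition}\label{prop-proj}
Let $n\ge2$, $p=n(n+1)$, $0<\delta<\half$ and $A,B\ge1$. Let $\Fk$ be a finite multiset of real
polynomials of degree at most $n$, with coefficient vectors in the unit ball of $\R^{n+1}$.
Suppose that for every $\rho>0$, each ball of radius $\rho$ contains at most
$A(1+\rho^2\delta^{-3})$ of them. For $a\in\Fk$ let $H_a$ be the set of $t\in[0,1]$ for which at
least $B$ members $b\in\Fk$ satisfy
$$
|a(t)-b(t)|\le\delta^2,\qquad|a'(t)-b'(t)|\le\delta .
$$
Then for every $\eps>0$,
$$
\sum_{a\in\Fk}\Leb(H_a)\le C_{n,\eps}\,\delta^{-\eps}(A/B)^{1/p}\,\#\Fk .
$$
\end{proposition}

Let $w(0)=1$, $w(\pm1)=\half$ and $w(j)=0$ for $|j|\ge2$. For $P\in\Z^N$ put
$w(P)=\prod_nw(P_n)$. Then $2^Nw(P)$ is the number of pairs $a,b\in\{0,1\}^N$ with $a-b=P$. Given
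$\delta>0$, we count nearly tangent pairs by
$$
W_N(\lam)=\sum_Pw(P)\,\one\{\pi_\lam P\in[-1,1]^2\},\qquad\mbox{where }\
\pi_\lam x=\Bigl(\frac{x(\lam)}{\delta^2},\frac{x'(\lam)}{\delta}\Bigr).
$$
For every bounded set $K\subset\R^2$,
\begin{equation}\label{eq-CS}
\sup_{y\in\R^2}\ \sum_Pw(P)\,\one\{\pi_\lam P\in K+y\}\le C_KW_N(\lam).
\end{equation}
To see this, let $n_i$ be the number of $a\in\{0,1\}^N$ with $\pi_\lam a$ in the $i$-th square of
the unit grid. By the Cauchy--Schwarz inequality the left-hand side is at most
$C_K2^{-N}\sum n_i^2$, while $2^{-N}\sum n_i^2\le W_N(\lam)$.

\begin{proposition}\label{prop-tang}
Let $I\subset(\half,1)$ be a compact interval, and let $\delta=2^{-\ell N/2}$, where $\ell<1$ is
sufficiently close to $1$, depending on $I$. Then for every $\eps>0$ we have
$W_N(\lam)\le e^{\eps N}$ for most $\lam\in I$.
\end{proposition}

{\em Proof.} Since $W_N$ is nondecreasing in $\delta$, we may treat the two sides of $2^{-2/3}$
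separately, with different values of $\ell$.

First let $I=[\lam_0,2^{-2/3}]$ and $\ell\ge8/9$. Suppose that $P=\lam^mQ$, with $Q(0)\ne0$,
contributes to $W_N(\lam)$. Then $|Q(\lam)|+|Q'(\lam)|\le C\delta\lam^{-m}$, so Lemma
\ref{lem-trans} gives $\lam^m\le C\delta$, and hence $m\ge N/3$. The polynomials with a given $m$
have total weight $2^{N-m-1}$. By Lemma \ref{lem-trans} again,
$$
\int_I(W_N-1)\,d\lam\le C\sum_{m\ge N/3}2^{N-m}\delta^2\lam_0^{-m}
\le C\,2^{(1-\ell)N}(2\lam_0)^{-N/3}.
$$
This is exponentially small if $\ell$ is close to $1$, and Markov's inequality applies.

Now let $I\subset[2^{-2/3},1)$ and $\ell=8/9$, so that $\delta^{-3}=2^{4N/3}$. We will apply
Lemma \ref{lem-lattice} with $b=\log2$, $\beta=1.673\ldots$, and
$$
L=L_\lam=\{(P,\pi_\lam P):\ P\in\Z^N\}\subset\R^N\times\R^2 .
$$
Write the Gaussian vector as $X=(x,z)$, with $x\in\R^N$ and $z\in\R^2$.

\smallskip

{\em Step 1: typical vectors.} Call $x\in\R^N$ {\em typical} if
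$$
\beta\sum_{i=m}^{N-1}x_i^2\le0.55(N-m)+\sqrt N\qquad\mbox{for all }0\le m<N .
$$
In particular, $\|x\|^2\le N$. Since $\beta\E x_i^2=\half$, the strong law of large numbers shows
that $x$ is typical with probability tending to $1$. By (\ref{eq-poisson}) for the group $\Z$,
the number of typical vectors in a coset of $\Z^N$ whose first $m$ coordinates are prescribed is
at most
\begin{equation}\label{eq-count}
e^{\sqrt N}\Bigl(e^{0.55}\sum_{j\in\Z}e^{-\beta j^2}\Bigr)^{N-m}\le e^{\sqrt N}\,2^{4(N-m)/3}.
\end{equation}
Here we used $e^{0.55}<1.74$, $\sum e^{-\beta j^2}<1.38$ and $2^{4/3}>2.5$.

A {\em layer} is the set of typical vectors in one coset of $\Z^N$ with one value of
$\lfloor\|x\|^2\rfloor$. A typical $x$ is {\em heavy at $\lam$} if at least $e^{\eps N}$ vectors
$y$ in its layer satisfy $\pi_\lam(y-x)\in[-1,1]^2$.

\smallskip

{\em Step 2: heavy vectors are rare.} We claim that, uniformly over all layers $\Fk$,
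\begin{equation}\label{eq-heavy}
\sum_{x\in\Fk}\Leb\{\lam\in I:\ x\mbox{ is heavy at }\lam\}\le Ce^{-cN}\#\Fk .
\end{equation}
Split $\Fk$ into groups according to the positions and values of the coordinates with $|x_i|>D$.
The integer parts of these coordinates determine the group, and their absolute values add up to
at most $2N/D$. So the number of groups is at most
$$
\Bigl(e^{2/\sqrt D}\sum_{j\in\Z}e^{-\sqrt D|j|}\Bigr)^N .
$$
Fix $D$ so large that this is at most $e^{\eps N/8}$. Two members of a group differ by an integer
vector with entries in $[-2D,2D]$. Let $k$ be given by Lemma \ref{lem-remez} for $2D$ and $I$.
Put $\eta=\eps/(16k)$ and fix an integer $n\ge\max(2,1/\eta)$.

Cut $I$ into intervals $J=[\lam_J,\lam_J+\tau]$, with $\tau$ comparable to $e^{-\eta N}$. For
$x\in\Fk$ let $x^J$ be the Taylor polynomial of degree $n$, at $t=0$, of the function
$N^{-1}x(\lam_J+\tau t)$. The derivatives of $x$ of order at most $n+1$ are $O(\sqrt N)$ on $I$.
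Hence $x^J$ lies in the unit ball, and it approximates this function in $C^1[0,1]$ with error at
most $\delta^2/4$.

Suppose that, for two or more members $x$ of one group, the polynomials $x^J$ lie in a given ball
of radius $\rho$. Let $m$ be the first position at which these members do not all agree, and let
$x,y$ be two of them with $x_m\ne y_m$. By Lemma \ref{lem-remez},
$$
2^{-2m/3}\tau^k/C\le\sup_J|x-y|\le CN(\rho+\delta^2).
$$
By (\ref{eq-count}), the number of these members is at most
$Ce^{\sqrt N}N^2\tau^{-2k}\delta^{-3}(\rho+\delta^2)^2$. Summing over the groups, we see that the
multiset $\{x^J:x\in\Fk\}$ satisfies the hypothesis of Proposition \ref{prop-proj} with
$A=e^{\eps N/2}$. Take $B=e^{\eps N}$. If $x$ is heavy at $\lam_J+\tau t$, then $t\in H_{x^J}$.
Applying the proposition with a sufficiently small exponent in place of its $\eps$, and summing
over $J$, we obtain (\ref{eq-heavy}).

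\smallskip

{\em Step 3: the entropy bound.} Conditionally on being typical and on its layer, the Gaussian
vector $x$ is uniformly distributed on that layer, up to a factor $e^\beta$. Let $\Gk_\lam$ be
the set of $(x,z)$ such that $x$ is typical and not heavy at $\lam$, and $\|z\|\le\sqrt N$. By
(\ref{eq-heavy}), Fubini's theorem and Markov's inequality, we have
$\Prob(X\notin\Gk_\lam)=o(1)$ uniformly for most $\lam\in I$.

On a coset of $L_\lam$, both $x+\Z^N$ and $\pi_\lam x-z$ are constant. For the points of
$\Gk_\lam$ in this coset, $x$ thus belongs to one of $O(N)$ layers, and $\pi_\lam x$ belongs to
one of $O(N)$ unit squares. Since these $x$ are not heavy, there are at most $CN^2e^{\eps N}$
such points. Conditioning on the coset, we get
$$
\Prob\bigl(X\in\Gk_\lam,\ \Lambda(X)>2\eps N\bigr)\le CN^2e^{-\eps N}.
$$
By (\ref{eq-poisson}) we have $0\le\Lambda(X)\le\beta\|X\|^2+N$, so $\E\Lambda^2=O(N^2)$. The
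Cauchy--Schwarz inequality now gives $\E\Lambda\le2\eps N+o(N)$. By Lemma \ref{lem-lattice},
$$
W_N(\lam)\le4\sum_{v\in L_\lam}2^{-\|v\|^2}\le e^{3\eps N}
$$
for most $\lam\in I$. Since $\eps$ is arbitrary, we are done. \qed

\medskip

The bound on tangencies yields a mean value estimate for products of Riesz type.

\begin{proposition}\label{prop-riesz}
For every compact interval $I\subset(\half,1)$ there exists $\ell_2<1$, with
$2^{-\ell_2}<\min I$, such that the following holds. For every $D\ge1$ there are $\alpha>0$ and
sets $G_N\subset I$, with $\Leb(I\setminus G_N)\le Ce^{-cN}$, for which
\begin{equation}\label{eq-riesz}
\int_{G_N}\int_{T\le|\xi|\le2T}\ \prod_{n=m}^{N-1}h(\xi\lam^n)\,d\xi\,d\lam\le CT .
\end{equation}
This holds uniformly over $T\ge2^{\ell_2N}$, $0\le m<N$, and all nonnegative trigonometric
polynomials $h(t)=\sum_{|j|\le D}h_je(jt)$ with $h_0=1$ and $|h_j|\le w(j)+\alpha$.
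\end{proposition}

{\em Proof.} Let $I^+\subset(\half,1)$ be a compact interval containing $I$ in its interior.
Choose $\ell$ as in Proposition \ref{prop-tang} for $I^+$, with $2^{-\ell}<\min I^+$. Fix
$\ell<\ell_1<\ell_2<1$, and put $\delta=2^{-\ell N/2}$ and $\delta_1=2^{-\ell_1N/2}$. Let $k$ be
given by Lemma \ref{lem-remez} for $D$ and $I^+$. Choose $\alpha,\eps>0$ so small that
\begin{equation}\label{eq-choice}
(\delta_1/\delta)^{2/k}(1+3D\alpha)^Ne^{\eps N}\le1 .
\end{equation}
Let $E=\{\lam\in I^+:W_N(\lam)>e^{\eps N}\}$. Define $G_N$ to be the set of $\lam\in I$ such that
$\Leb(J\cap E)\le|J|/2$ for every interval $J\ni\lam$. By the Hardy--Littlewood maximal inequality
and Proposition \ref{prop-tang}, we have $\Leb(I\setminus G_N)\le Ce^{-cN}$.

Put $w^*=w+\alpha\one_{[-D,D]}$ and $w^*(P)=\prod_nw^*(P_n)$. On $\Z$, the function $w^*$ is at
most the convolution of $w$ with $\one_{\{0\}}+\alpha\one_{[-D,D]}$. Thus (\ref{eq-CS}) gives,
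for bounded $K$,
\begin{equation}\label{eq-wstar}
\sum_Pw^*(P)\,\one\{\pi_\lam P\in K\}\le C_K(1+3D\alpha)^Ne^{\eps N}
\qquad(\lam\in I^+\setminus E).
\end{equation}

Choose a smooth function $\chi$, supported in the $\delta_1$-neighborhood of $G_N$, with
$\one_{G_N}\le\chi\le1$ and $|\chi^{(j)}|\le C_j\delta_1^{-j}$. Fix a smooth even $\phi\ge0$,
supported in $\half\le|\xi|\le3$ and equal to $1$ for $1\le|\xi|\le2$. Since $h\ge0$, we may
insert these majorants in (\ref{eq-riesz}). Expanding the product, we bound its left-hand side by
$$
\sum_Pw^*(P)\Bigl|\iint\chi(\lam)\,\phi(\xi/T)\,e(\xi P(\lam))\,d\xi\,d\lam\Bigr| .
$$
The term $P=0$ is $O(T)$. For $P\ne0$, use a fixed smooth cutoff in the variable
$P'(\lam)/\delta_1$ to split the integral into a part where $|P'|\ge\delta_1/2$ and a part where
$|P'|\le\delta_1$. The derivatives of $P$ of each order are bounded on $I^+$, uniformly in $P$.
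So, integrating by parts in $\lam$, we see that the first part is $O_j(T(T\delta_1^2)^{-j})$ for
every $j$. In the second part, the integral in $\xi$ equals $T\wh\phi(TP(\lam))$, which obeys the
same bound unless $|P(\lam)|\le\delta_1^2$. These errors add up to $O(T)$, because
$T\delta_1^2\ge2^{(\ell_2-\ell_1)N}$ and $\sum w^*(P)\le C^N$. It remains to show that
\begin{equation}\label{eq-EP}
\sum_{P\ne0}w^*(P)\Leb(E_P)\le C,\qquad
E_P=\{\lam\in{\rm supp}\,\chi:\ |P|\le\delta_1^2,\ |P'|\le\delta_1\}.
\end{equation}

Let $J$ be a component of $\{\lam\in I^+:|P(\lam)|\le\delta^2\}$ which meets $E_P$. On an interval
of length $1/N$, Lemma \ref{lem-remez} gives $\sup|P|\ge cN^{-k}(\min I^+)^N>\delta^2$. Hence
$|J|\le1/N$. It follows that $J$ lies in the interior of $I^+$, that $\sup_J|P|=\delta^2$, and
that each power $\lam^i$ with $i<N$ varies on $J$ by a bounded factor. By Lemma \ref{lem-remez},
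$$
\Leb(J\cap E_P)\le C(\delta_1/\delta)^{2/k}|J| .
$$
Since $|P''|\le C$, the interval $J$ contains the $c\delta$-neighborhood of a point of $E_P$. In
particular $J$ meets $G_N$, so $|J|\le2\Leb(J\setminus E)$. Moreover, $|P'|\le C\delta$ on $J$,
because $|J|\ge c\delta$, while $|P|\le\delta^2$ and $|P''|\le C$ on $J$. Summing over $J$, we get
$$
\Leb(E_P)\le C(\delta_1/\delta)^{2/k}\,
\Leb\{\lam\in I^+\setminus E:\ \pi_\lam P\in[-C,C]^2\}.
$$
Now (\ref{eq-EP}) follows from (\ref{eq-wstar}) and (\ref{eq-choice}). \qed

\medskip

We prove the asymptotic formula for strings with prescribed initial digits, since this is needed
for Theorem \ref{th-local}. It is convenient to drop the factor $1-\lam$. For $u\in\{0,1\}^m$,
let $\mu_u$ be $2^{-m}$ times the distribution of $\sum_{n\ge0}a_n\lam^n$, where the sequence $a$
begins with $u$ and continues with independent fair digits. For $u,v\in\{0,1\}^m$, let
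$R_N^{u,v}(s)$ be $2^{-N}$ times the number of pairs $a\ne b$ in $\{0,1\}^N$ which begin with $u$
and $v$ respectively and satisfy $|a(\lam)-b(\lam)|\le s2^{-N}$.

\begin{proposition}\label{prop-main}
Fix a compact interval $I\subset(\half,1)$, $m\ge0$ and $u,v\in\{0,1\}^m$. There is $c>0$ such
that, for $\lam\in I$ outside a set of Hausdorff dimension less than one, $\mu_u$ and $\mu_v$
have densities $g_u,g_v\in L^2$, and for all large $N$,
$$
R_N^{u,v}(s)=2s\int g_ug_v+O\bigl((1+s)e^{-cN}\bigr)\qquad\mbox{uniformly for }0\le s\le e^{cN}.
$$
\end{proposition}

{\em Proof.} Put $\wt w(P)=2^{-m}\prod_{n\ge m}w(P_n)$ if $P\in\Z^N$ begins with $u-v$, and
$\wt w(P)=0$ otherwise. Then $\sum\wt w(P)\le2^N$ and
$$
R_N^{u,v}(s)=\sum_{P\ne0}\wt w(P)\,\one\{|P(\lam)|\le s2^{-N}\}.
$$
Let $\sigma(P)$ be the number of $n\ge m$ with $P_n\ne0$. For complex $z$ we have
\begin{align*}
\Pi_N(z,\xi)&:=\sum_P\wt w(P)z^{\sigma(P)}e(\xi P(\lam))\\
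&\phantom{:}=2^{-m}e\bigl(\xi(u-v)(\lam)\bigr)\prod_{n=m}^{N-1}\bigl(1+z\cos2\pi\xi\lam^n\bigr).
\end{align*}
Let $\kappa_N(\xi)=2^{-N}\Pi_N(1,\xi)$. Then $|\kappa_N|\le1$, and $|\kappa_N|$ is nonincreasing
in $N$. The limit $\kappa=\overline{\wh\mu_u}\,\wh\mu_v$ of $\kappa_N$ satisfies
\begin{equation}\label{eq-kappa}
|\kappa|=|\wh\mu_u|^2=|\wh\mu_v|^2,\qquad|\kappa_N(\xi)-\kappa(\xi)|\le C|\xi|\lam^N .
\end{equation}
Let $\ell_2$ be as in Proposition \ref{prop-riesz}. Take $\eps\in(0,\frac14)$ with
$1-2\eps\ge\ell_2$ and $2^{2\eps}\max I<1$. One more condition on $\eps$ will appear in Step 3.
Set
$$
T_-=2^{(1-\eps)N},\qquad T_+=2^{(1+2\eps)N},\qquad
r_0=2^{-(1-2\eps)N},\qquad\Delta=2^{-(1+\eps)N}.
$$

\smallskip

{\em Step 1: intermediate frequencies.} For most $\lam\in I$,
\begin{equation}\label{eq-mid}
M_N(\lam):=\int_{2^{\eps N}\le|\xi|\le2T_-}|\kappa_N(\xi)|\,d\xi\le e^{-cN}.
\end{equation}
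Indeed, for an integer $j$ with $\eps N-1\le j\le(1-\eps)N+1$, let
$N'=\min(N,\lfloor j/\ell_2\rfloor)$. Since $|\kappa_N|\le|\kappa_{N'}|$, Proposition
\ref{prop-riesz} with $h(t)=1+\cos2\pi t$ gives
$$
\int_{G_{N'}}\int_{2^j\le|\xi|\le2^{j+1}}|\kappa_N|\,d\xi\,d\lam\le C\,2^{j-N'}.
$$
Both $N'$ and $N'-j$ are at least $cN$, so Markov's inequality yields (\ref{eq-mid}).

Majorize $\one_{[-1,1]}$ by a Schwartz function whose Fourier transform is supported in $[-1,1]$.
We see that whenever (\ref{eq-mid}) holds,
\begin{equation}\label{eq-crude}
\sum_P\wt w(P)\,\one\{|P(\lam)|\le r_0\}\le Cr_02^N\int_{|\xi|\le1/r_0}|\kappa_N|\,d\xi
\le C\,2^{3\eps N}.
\end{equation}

\smallskip

{\em Step 2: sparse polynomials.} There is $c_0\in(0,1)$, depending only on $I$, such that for
most $\lam\in I$,
\begin{equation}\label{eq-sparse}
P\ne0,\quad\wt w(P)\ne0,\quad|P(\lam)|\le r_0\qquad\Longrightarrow\qquad\sigma(P)\ge c_0N .
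\end{equation}
Indeed, $r_0\le2^{-\ell_2N}$. By Lemma \ref{lem-remez} with $D=1$, each nonzero $\{0,\pm1\}$
polynomial of degree less than $N$ satisfies $|P|\le r_0$ on a subset of $I$ of measure at most
$C(2^{-\ell_2}/\min I)^{N/k}$. The exponential growth rate of the number of $P$ with
$\sigma(P)<c_0N$ tends to zero with $c_0$, so a union bound applies.

\smallskip

{\em Step 3: high frequencies.} Fix an even Schwartz function $\varphi\ge0$ with $\int\varphi=1$
and ${\rm supp}\,\wh\varphi\subset[-1,1]$. Fix a smooth even $\omega$ with
$\one_{[-1,1]}\le\omega\le\one_{[-2,2]}$. For $0\le r\le1/T_-$ define $\Phi_r$ and $\psi_r$ by
$$
\Phi_r=\one_{[-r,r]}*T_+\varphi(T_+\,\cdot\,),\qquad
\wh\psi_r(\xi)=\wh\Phi_r(\xi)\bigl(1-\omega(\xi/T_-)\bigr).
$$
Then $|\psi_r|\le C$, and $|\psi_r(x)|\le4^{-N}$ for $|x|>r_0$, because $r_0T_-=2^{\eps N}$.
Also, $\wh\psi_r$ is supported in $T_-\le|\xi|\le T_+$ and $|\wh\psi_r(\xi)|\le1/|\xi|$. Consider
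the following polynomial in $z$:
\begin{equation}\label{eq-S}
S_r(z,\lam)=\sum_{P\ne0}\wt w(P)z^{\sigma(P)}\psi_r(P(\lam))
=\int\wh\psi_r(\xi)\bigl(\Pi_N(z,\xi)-\wt w(0)\bigr)\,d\xi .
\end{equation}
We estimate it in two ways on a circle $|z-1|=\varrho$, whose radius will not depend on $\eps$.

Let $\gamma=c_0/48$. Choose a trigonometric polynomial $q\ge0$ with mean $\gamma$ and
$q(\half)>1$, for example a multiple of a translated Fej\'er kernel. Let $D$ be its degree, and
take $\alpha$ and $G_N$ from Proposition \ref{prop-riesz} for this $D$. There is $y_0>0$ such
that $q(t)\ge1$ whenever $y:=1+\cos2\pi t<y_0$. Put $\varrho=\min(\half,\alpha/3,\gamma y_0)$.
For $|z-1|=\varrho$ we have
$$
|1+z\cos2\pi t|\le h(t):=1+({\rm Re}\,z)\cos2\pi t+2\varrho q(t)+\varrho^2/y_0 .
$$
Indeed, the left-hand side is $|y+(z-1)\cos2\pi t|$. If $y<y_0$, it is at most
$y+\varrho\le h(t)$. If $y\ge y_0$, use $|y+\zeta|\le y+{\rm Re}\,\zeta+|\zeta|^2/(2y)$. The mean
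$h_0$ of $h$ lies in $[1,1+3\gamma\varrho]$, and $|h_j|\le w(j)+3\varrho$ for $j\ne0$. So
Proposition \ref{prop-riesz} applies to $h/h_0$. Splitting the integral in (\ref{eq-S}) into
$O(N)$ dyadic ranges, we obtain
\begin{equation}\label{eq-circle}
\int_{G_N}|S_r(z,\lam)|\,d\lam\le CNe^{3\gamma\varrho N}\qquad\mbox{for }|z-1|=\varrho .
\end{equation}

Let $\Gamma$ be the arc of this circle on which ${\rm Re}(z-1)\le-\varrho/2$. It is one third of
the circle, and $|z|\le e^{-\varrho/4}$ on it. Let $G$ be the set of $\lam\in G_N$ satisfying
(\ref{eq-mid}) and (\ref{eq-sparse}). The sum in (\ref{eq-S}), together with (\ref{eq-crude}),
gives
\begin{equation}\label{eq-arc}
|S_r(z,\lam)|\le C\,2^{3\eps N}e^{-c_0\varrho N/4}\qquad\mbox{for }z\in\Gamma,\ \lam\in G .
\end{equation}
Here the terms with $|P(\lam)|>r_0$ contribute at most $2^{-N}$.

Since $\log|S_r(\cdot,\lam)|$ is subharmonic, Jensen's inequality on the complementary arc yields
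$$
|S_r(1,\lam)|\le\Bigl(\sup_\Gamma|S_r(\cdot,\lam)|\Bigr)^{1/3}
\Bigl(\frac32\int_0^1|S_r(1+\varrho e(t),\lam)|\,dt\Bigr)^{2/3}.
$$
By (\ref{eq-circle}), (\ref{eq-arc}) and H\"older's inequality,
$$
\int_G|S_r(1,\lam)|\,d\lam\le CN\,2^{\eps N}e^{-c_0\varrho N/12+2\gamma\varrho N}
=CN\,2^{\eps N}e^{-c_0\varrho N/24}.
$$
We now fix $\eps$ so that also $2^{3\eps}<e^{c_0\varrho/24}$. The set
${\mathcal R}=\Delta\Z\cap[0,1/T_-]$ has at most $2^{2\eps N}+1$ elements. By Markov's inequality
and (\ref{eq-mid}), there is $c_1>0$ such that
$$
\Xi_N(\lam):=M_N(\lam)+\max_{r\in{\mathcal R}}|S_r(1,\lam)|\le e^{-c_1N}
$$
outside a subset of $I$ of measure at most $Ce^{-c_1N}$.

\smallskip

{\em Step 4: the exceptional set.} The function $\Xi_N$ has Lipschitz constant at most
$e^{C_1N}$ on $I$, for some $C_1$. Cut $I$ into equal intervals of length between
$\half e^{-(C_1+c_1)N}$ and $e^{-(C_1+c_1)N}$. If $\Xi_N>2e^{-c_1N}$ at a point of one of them,
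then $\Xi_N>e^{-c_1N}$ on all of it. Hence there are at most $Ce^{C_1N}$ such intervals. The set
of $\lam$ with $\Xi_N(\lam)>2e^{-c_1N}$ for infinitely many $N$ therefore has Hausdorff dimension
at most $C_1/(C_1+c_1)<1$. Fix $\lam\in I$ outside this set.

\smallskip

{\em Step 5: the main term.} For large $N$, the integral of $|\kappa|$ over
$2^{\eps N}\le|\xi|\le2^{\eps(N+1)}$ is at most $M_N(\lam)$. Summing these bounds, we get
$\int_{|\xi|\ge2^{\eps N}}|\kappa|\le Ce^{-c_1N}$. By (\ref{eq-kappa}) and Plancherel's theorem,
the densities $g_u,g_v\in L^2$ exist and $\int\kappa=\int g_ug_v$. For $r\in{\mathcal R}$,
$$
\sum_{P\ne0}\wt w(P)\Phi_r(P(\lam))=S_r(1,\lam)
+\int\wh\Phi_r(\xi)\,\omega(\xi/T_-)\bigl(2^N\kappa_N(\xi)-\wt w(0)\bigr)\,d\xi .
$$
Since $|\wh\Phi_r|\le2r$, the term $\wt w(0)$ contributes $O(rT_-)$. The term $2^N\kappa_N$
contributes at most $2r2^NM_N(\lam)$ in the range $|\xi|\ge2^{\eps N}$. In the remaining range we
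use (\ref{eq-kappa}) and $\wh\Phi_r(\xi)=2r(1+O(|\xi|/T_-))$. Altogether,
\begin{equation}\label{eq-smooth}
\sum_{P\ne0}\wt w(P)\Phi_r(P(\lam))=2r2^N\int g_ug_v+O\bigl((1+r2^N)e^{-cN}\bigr).
\end{equation}
Finally, let $r=s2^{-N}\le1/(2T_-)$. Since $\Delta T_+=2^{\eps N}$, there are
$r_\pm\in{\mathcal R}$ with $|r_\pm-r|\le2\Delta$ and
$$
\Phi_{r_-}-4^{-N}\le\one_{[-r,r]}\le\Phi_{r_+}+4^{-N};
$$
if $r<\Delta$, we take $r_-=0$. Apply (\ref{eq-smooth}) to $r_\pm$, and note that
$2^N\Delta=2^{-\eps N}$. \qed

\medskip

{\em Proof of Theorem \ref{th-main}.} Apply Proposition \ref{prop-main} with $m=0$, and write
$R_N$ and $g$ for the corresponding count and density. Then $R_2(s,\lam,2^N)=R_N(s/(1-\lam))$ and
$\int f_\lam^2=(1-\lam)^{-1}\int g^2$. Decreasing $c$, we obtain (\ref{eq-main}). \qed

\medskip

{\em Proof of Corollary \ref{cor}.} Since $\int f_\lam^2\ge1$, the estimate (\ref{eq-main})
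covers the range $e^{-cN/2}\le s\le4$. For $4\le s\le2^N$ we have
$$
s/2\le1+R_2(s,\lam,2^N)\le Cs\bigl(1+R_2(1,\lam,2^N)\bigr).
$$
Both bounds follow from the Cauchy--Schwarz inequality, after partitioning $[0,1]$ into intervals
of length $s2^{-N}$ and $2^{-N}$ respectively. \qed

\medskip

{\em Proof of Theorem \ref{th-local}.} (i) For a.e.\ $\lam$, Proposition \ref{prop-main} applies
to all $m,u,v$ at once. We again drop the factor $1-\lam$. Summing over $v$, we see that the
pairs in which $a$ begins with $u$ contribute $2s\int g_ug$ in the limit, where $g=\sum_vg_v$.
The corresponding points $a(\lam)$ and the support of $g_u$ lie in an interval $J_u$ of length
$\lam^m/(1-\lam)$. Summing over the $u$ with $J_u\subset J$ gives a lower bound, and summing over
those with $J_u\cap J\ne\emptyset$ gives an upper bound. Both bounds tend to $2s\int_Jg^2$ as
$m\to\infty$.

(ii) Separating even and odd digits, we write $\nu_\lam$ as a convolution of two scaled copies of
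$\nu_{\lam^2}$. For a.e.\ $\lam>2^{-1/2}$ these have $L^2$ densities. By \cite{MS}, an absolutely
continuous Bernoulli convolution is equivalent to Lebesgue measure on its supporting interval.
Hence $f_\lam$ is continuous, and it is positive on $(0,1)$.

Call a pair $x\ne y$ in $A_N(\lam)$ {\em close} if $|F_\lam(x)-F_\lam(y)|\le s2^{-N}$. Let
$K\subset(0,1)$ be a compact interval. For close pairs with $x\in K$ we have, uniformly,
$|F_\lam(x)-F_\lam(y)|=(f_\lam(x)+o(1))|x-y|$. Applying (i) on the intervals of a fine partition
of $K$, we find that the number of such pairs is $(2s\nu_\lam(K)+o(1))2^N$.

It remains to control the endpoints. Let $U_N$ be the number of close pairs in $[0,1-\lam)$. All
points of $A_N(\lam)$ in this interval have $a_0=0$, and $F_\lam(\lam x)=F_\lam(x)/2$ for $x$ in
it. So the number of close pairs in $[0,\lam^k(1-\lam))$ is $U_{N-k}$. Taking $k=1$ and
$K=[\lam(1-\lam),1-\lam]$, we get $U_N\le U_{N-1}+C2^N$, whence $U_N=O(2^N)$. Thus the pairs in
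$[0,\lam^k(1-\lam))$ contribute $O(2^{-k})$ to $\wt R_2$. The endpoint $1$ is treated in the same
way, using the map $x\mapsto1-\lam+\lam x$. Letting $K$ increase to $(0,1)$ completes the proof.
\qed

\medskip

{\em Proof of Theorem \ref{th-fail}.} We apply a counting argument going back to Garsia
\cite{Ga} to values and derivatives together. Let $\theta=\theta_0^{1/j}$ and $\lam_0=1/\theta$.
Then $\theta$ is an algebraic integer, and its conjugates $\theta_i$, $i\ge1$, are $j$-th roots of
conjugates of $\theta_0$. Hence $\prod_i\max(1,|\theta_i|)\le\theta_0$.

For $a\in\{0,1\}^N$, the numbers $\theta^Na(\lam_0)$ and $\theta^Na'(\lam_0)$ belong to
$\Z[\theta]$, and their $i$-th conjugates are at most $N^2\max(1,|\theta_i|)^N$ in modulus. Since
$\Z[\theta]$ is a lattice in the Minkowski embedding, the vector $(a(\lam_0),a'(\lam_0))$ takes
at most $N^C\theta_0^{2N}$ values. By the Cauchy--Schwarz inequality, there are at least
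$4^NN^{-C}\theta_0^{-2N}-2^N$ pairs $a\ne b$ for which $a-b$ has a multiple zero at $\lam_0$. For
each of them, $|a(\lam)-b(\lam)|\le s2^{-N}$ whenever $|\lam-\lam_0|\le c\sqrt s\,2^{-N/2}$.
Therefore
$$
\int_IR_2(s,\lam,2^N)\,d\lam\ge c\sqrt s\,N^{-C}\bigl(\sqrt2/\theta_0^2\bigr)^N,
$$
and $\sqrt2/\theta_0^2=1.022\ldots$. \qed

\section{Appendix: the decoupling estimate}

Here we prove Proposition \ref{prop-proj}. We follow the scheme of Gan, Guo and Wang \cite{GGW},
who treat projections at equal scales in all directions, and we use the iteration in small steps
of Pramanik and Seeger \cite{PrS}.

We need the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG} in the following form.
Let $d\ge1$, $p\ge d(d+1)$, and let $K$ be a power of $2$. Suppose that for $1\le i\le K$ the
Fourier transform of $f_i$ is supported within distance $C_0K^{-d}$ of the arc
$\{(s,s^2,\ldots,s^d):\frac{i-1}K\le s\le\frac iK\}$. Then
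\begin{equation}\label{eq-dec}
\Bigl\|\sum_if_i\Bigr\|_p^p\le C_{\eps,d,p,C_0}\,K^{p-1-d(d+1)/2+\eps}\sum_i\|f_i\|_p^p .
\end{equation}
For $p=d(d+1)$ this is the $\ell^2$ decoupling inequality, in the form given in
\cite[Th.\,1.2 and Sec.\,3.3]{GLYZ}, followed by H\"older's inequality. Larger $p$ are obtained
by the usual interpolation with $p=\infty$. By Fubini's theorem, (\ref{eq-dec}) also holds for
functions on $\R^{n+1}$ whose Fourier supports are sent into these neighborhoods by one
surjective linear map $\R^{n+1}\to\R^d$.

\medskip

{\em Proof of Proposition \ref{prop-proj}.} Tile the plane by $\delta^2\times\delta$ cells. For
$t\in[0,1]$, mark the cells which contain $(a(t),a'(t))$ for some $a\in\Fk$ with $t\in H_a$. At
most $9\,\#\Fk/B$ cells are marked. Take a nonnegative Schwartz function adapted to a cell, which
is at least $1$ on the cell and has Fourier support in
$[-\delta^{-2},\delta^{-2}]\times[-\delta^{-1},\delta^{-1}]$. Let $g_t$ be the sum of its
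translates to the marked cells. Then
$$
\Leb(H_a)\le{\mathcal A}g(a):=\int_0^1g_t(a(t),a'(t))\,dt,\qquad
\|g\|_p^p:=\int_0^1\|g_t\|_p^p\,dt\le C\delta^3\,\frac{\#\Fk}{B}.
$$
By H\"older's inequality, it suffices to prove that for every $\eps>0$,
\begin{equation}\label{eq-goal}
\sum_{a\in\Fk}|{\mathcal A}g(a)|^p\le C\delta^{-5\eps}A\,\delta^{-3}\|g\|_p^p .
\end{equation}

Let $K$ be a large power of $2$, depending only on $n$ and $\eps$. A smooth partition of unity in
frequency splits $g$ into $O_K(\log^2(1/\delta))$ pieces. Each piece has norm $O_K(\|g\|_p)$, and
for all $t$ it has Fourier support in one rectangle
$$
|\xi-\xi_0|\le K^{-n}\max(1,|\xi_0|),\qquad|\eta-\eta_0|\le K^{-n}\max(1,|\eta_0|).
$$
We consider one piece and call it $g$ again. Put $Y=\max(1,|\eta_0|)$ and $T=\max(Y,|\xi_0|)$, so
that $Y\le C\delta^{-1}$ and $T\le C\delta^{-2}$.

Fix a Schwartz function $\Omega$ on $\R^{n+1}$ which is at least $1$ on the unit ball and has
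Fourier support in the unit ball. For $\tau=K^{-i}$, $i\ge0$, let $J$ run over the partition of
$[0,1]$ into intervals of length $\tau$, and put
$$
f_J(a)=\Omega(a)\int_Jg_t(a(t),a'(t))\,dt,\qquad\Sigma(\tau)=\tau^{1-p}\sum_J\|f_J\|_p^p .
$$
H\"older's inequality gives $\Sigma(\tau)\le\Sigma(\tau/K)$. It also gives
$\Sigma(\tau)\le C\|g\|_p^p$, since the map $a\mapsto(a(t),a'(t),a_2,\ldots,a_n)$ has Jacobian
$1$. Define
$$
V(\tau)=\prod_{j=1}^n\max\bigl(1,\,T\tau^j,\,Y\tau^{j-1}\bigr).
$$
Then $V(1)=T^n$, and $V(\tau)=Y$ for $\tau\le1/T$. We claim that
\begin{equation}\label{eq-step}
\Sigma(\tau)\le K^{2\eps}\,\frac{V(\tau/K)}{V(\tau)}\,\Sigma(\tau/K),
\end{equation}
unless $\tau$ is within a factor $K^n$ of one of the numbers $Y/T$, $T^{-1/j}$, $Y^{-1/j}$, where
$1\le j\le n$. There are $O_n(1)$ such exceptional $\tau$, and for them (\ref{eq-step}) holds
with an extra factor $K^{n^2}$.

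To prove the claim, let $J=[t_0,t_0+\tau]$, and let $J'$ be one of its $K$ subintervals of length
$\tau/K$. A point $\zeta$ in the Fourier support of $f_{J'}$ lies within distance $1$ of a linear
functional $a\mapsto\xi a(t)+\eta a'(t)$, with $(\xi,\eta)$ in our rectangle and
$t=t_0+\tau s\in J'$. The value of $\zeta$ on the polynomial $((\,\cdot-t_0)/\tau)^j$ is
therefore
$$
\zeta_j=\xi s^j+\eta\tau^{-1}js^{j-1}+O_n(\tau^{-j}),\qquad1\le j\le n .
$$
For a non-exceptional $\tau$ there are two cases.

(a) Suppose that $\tau\ge K^nY/T$, so that $T=|\xi_0|$. Let $d$ be the number of $j\in[1,n]$ with
$T\tau^j>1$. For these $j$ we have $T\tau^j\ge K^n$, and hence
$$
\zeta_j/\xi_0=s^j+O_n(K^{-n}),\qquad1\le j\le d .
$$

(b) Suppose that $\tau\le K^{-n}Y/T$. Let $d$ be the number of $j\in[1,n-1]$ with $Y\tau^j>1$.
For these $j$ we have $Y\tau^j\ge K^n$. So if $d\ge1$, then $Y=|\eta_0|$ and
$$
\frac{\tau\,\zeta_{j+1}}{(j+1)\eta_0}=s^j+O_n(K^{-n}),\qquad1\le j\le d .
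$$

In both cases $V(\tau/K)/V(\tau)=K^{-d(d+1)/2}$. If $d=0$, then (\ref{eq-step}) follows from
$\Sigma(\tau)\le\Sigma(\tau/K)$. If $d\ge1$, apply (\ref{eq-dec}) to $f_J=\sum_{J'}f_{J'}$, with
$C_0$ depending only on $n$, and sum over $J$. This gives (\ref{eq-step}), provided $K^\eps$
exceeds the constants in (\ref{eq-dec}) for all $d\le n$.

Iterating from $\tau=1$ down to the first $\tau\le1/T$, we find that $f=\Omega\cdot{\mathcal A}g$
satisfies
$$
\|f\|_p^p\le CT^{2\eps}\,YT^{-n}\|g\|_p^p .
$$
The Fourier support of $f$ lies in a ball of radius $CT$. By the Plancherel--P\'olya inequality,
the sum of $\sup|f|^p$ over the cubes of a grid of mesh $1/T$ is at most $CT^{n+1}\|f\|_p^p$. Each
cube contains at most $CA(1+T^{-2}\delta^{-3})$ members of $\Fk$. Hence
$$
\sum_{a\in\Fk}|{\mathcal A}g(a)|^p\le CT^{2\eps}A\Bigl(TY+\frac YT\,\delta^{-3}\Bigr)\|g\|_p^p
\le C\delta^{-4\eps}A\,\delta^{-3}\|g\|_p^p .
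$$
Adding up the pieces proves (\ref{eq-goal}). \qed

\end{document}
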